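\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\set}[1]{\left\{#1\right\}}
\DeclareMathOperator*{\esssup}{ess\,sup}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{There is no universal doubling subset of Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for an absolute constant $K$, no doubling subset of a Hilbert space, or of any superreflexive Banach space, contains bi-Lipschitz copies of all compact $K$-doubling subsets of $\ell_2$.
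\end{abstract}
\maketitle

\section{Introduction}
Throughout this paper, a metric space $(M,d)$ \emph{embeds} into a metric space $(N,\rho)$ when there are a map $f:M\to N$ and numbers $a,b>0$ with $a\,d(x,y)\le\rho(f(x),f(y))\le b\,d(x,y)$ for all $x,y\in M$. The \emph{distortion} of $f$ is then at most $b/a$. The space $M$ is \emph{$K$-doubling} if each of its closed balls can be covered by $K$ closed balls of half the radius, and \emph{doubling} if this holds for some $K$. We are concerned with the following question.
\begin{quote}
\emph{Given $K$, is there a doubling subset of Hilbert space into which every $K$-doubling subset of $\ell_2$ embeds?}
\end{quote}
Theorem~\ref{t:main} shows that the answer is negative as soon as $K$ exceeds an absolute constant. It stays negative if only compact sets have to be embedded, with no bound on the distortion, and if the target may lie in an arbitrary superreflexive Banach space.

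By Assouad's theorem~\cite{Assouad}, if $(M,d)$ is $K$-doubling and $0<\theta<1$, then $(M,d^\theta)$ embeds into $\R^n$ with $n$ depending only on $K$ and $\theta$. Fukano~\cite{Fukano} recently showed that a logarithmic loss in the distances is already enough. So one doubling target serves for all $K$-doubling spaces if the metric may be slightly altered. Without such an alteration, there are doubling spaces which do not embed even into $\ell_2$, see~\cite{Semmes,Laakso,LP}. Lang and Plaut~\cite{LP} asked whether every doubling subset of $\ell_2$ embeds into some $\R^n$, and Gupta, Krauthgamer and Lee~\cite{GKL} raised the same problem in the context of dimension reduction. The analogue for $L_p$, $p>2$, was disproved by Lafforgue and Naor~\cite{LN}, see also Bartal, Gottlieb and Neiman~\cite{BGN}. The Lang--Plaut problem itself was answered in a recent preprint of OpenAI~\cite{OpenAI}: every infinite-dimensional Banach space contains a compact set, doubling with an absolute constant, which embeds into no finite-dimensional normed space.

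That result excludes $\R^n$ as a target, and leaves open whether some other doubling subset of Hilbert space can take its place. This is the question above; we have not found it stated or answered in print. No single example can settle it, since a doubling subset of $\ell_2$ is an admissible target for itself. We therefore construct a random set, and prove that every given target fails for almost every outcome. The theorem of~\cite{OpenAI} follows as a special case (Corollary~\ref{c:countable}).

Our sets consist of sheets placed above coloured horizontal and vertical strips of the unit square, at a sequence of small scales. Near a point where the derivative of an embedding is almost extremal, uniform convexity forces the displacement between a sheet and the one below it to depend essentially only on the colour. As far as we know, the use of coloured strips, and of a derivative chosen to be extremal first in one direction and then in the other, goes back to~\cite{OpenAI}, and we claim no novelty for these two devices. Working near a place of almost maximal stretch is an older idea, see for instance~\cite{BK,Laakso,LP}. In a finite-dimensional target there is no room for many separated displacements of comparable length. In a general doubling target there is, because they may occur at different places. What we add is a random colouring of the horizontal strips and a counting argument. The colouring can be read off from the image of the embedding, whereas a doubling set can store only a bounded number of bits per strip.

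The theorem is stated and proved in Section~\ref{s:main}. Section~\ref{s:concluding} contains its consequences. Among them are a characterization of finite dimension within superreflexive spaces (Corollary~\ref{c:dimension}) and a version for quasi-isometric embeddings (Proposition~\ref{p:large}).

\section{Main theorem}\label{s:main}

\begin{thm}\label{t:main}
There are a probability space $(\Omega,\Prob)$ and compact metric spaces $X_\omega$, $\omega\in\Omega$, with the following properties.
\begin{itemize}
\item[(a)] Each $X_\omega$ is $80$-doubling, has Assouad dimension $2$, and embeds with distortion at most $45$ into every infinite-dimensional Banach space.
\item[(b)] Let $U$ be a doubling subset of a superreflexive Banach space. Then, for almost every $\omega$, no non-empty open subset of $X_\omega$ embeds into $U$.
\end{itemize}
In particular, for $K=80^7$, no such $U$ contains bi-Lipschitz copies of all compact $K$-doubling subsets of $\ell_2$.
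\end{thm}

We first build the spaces $X_\omega$. We then describe how an embedding into a uniformly convex space behaves at well chosen places. Finally we show that a doubling target allows this behaviour only for a null set of $\omega$.

Banach spaces are real. We use three standard facts.
\begin{itemize}
\item A Banach space is superreflexive if and only if it has an equivalent uniformly convex norm~\cite{Enflo}.
\item A Lipschitz map from an interval into a reflexive space is differentiable almost everywhere and is the Bochner integral of its derivative~\cite[Chapter~5]{BL}. Also, Lebesgue's differentiation theorem holds for Bochner integrable functions.
\item A subset $U$ of a Banach space $Y$ is doubling if and only if there are $C,q>0$ such that
\begin{equation}\label{e:packing}
\abs{A\cap B_Y(y,R)}\le C(R/s)^q
\end{equation}
for all $y\in Y$, all $0<s\le R$ and all $s$-separated sets $A\subset U$, see~\cite[Chapter~10]{Heinonen}.
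\end{itemize}
Dyadic intervals and squares are half-open, and a \emph{power of two} is one of the numbers $2,4,8,\ldots$

\subsection{Construction of the spaces $X_\omega$}
Fix a sequence $(m_j,W_j)_{j\ge1}$ of pairs of powers of two in which every such pair occurs infinitely often. Put
\[
r_0=1,\qquad r_j=\frac{r_{j-1}}{2^jm_jW_j}\le\frac{r_{j-1}}8 .
\]
Let $\Omega$ be the set of all families $\omega=(\omega_j(i):j\ge1,\ 0\le i<1/r_j)$ with $\omega_j(i)\in\set{1,\ldots,m_j}$. Under $\Prob$, the entries are independent and uniformly distributed.

\begin{defn}\label{d:space}
Let $\omega\in\Omega$. The \emph{horizontal strips of level $j$} are the sets $[0,1)\times[ir_j,(i+1)r_j)$, $0\le i<1/r_j$, and the $i$-th one has \emph{colour} $\omega_j(i)$. The \emph{vertical strips of level $j$} are the sets $[iW_jr_j,(i+1)W_jr_j)\times[0,1)$, $0\le i<1/(W_jr_j)$. They are coloured periodically $1,2,\ldots,m_j,1,2,\ldots$ For $p\in[0,1)^2$, let $h_j(p)$ and $v_j(p)$ be the colours of the horizontal and the vertical strip of level $j$ containing $p$.

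Let $T=\prod_{j\ge1}\set{0,1,\ldots,m_j}$. For $t\ne t'$ in $T$, put $d_T(t,t')=r_j$, where $j$ is the first index with $t_j\neq t'_j$. We give the compact space $[0,1]^2\times T$ the metric
\[
d((p,t),(p',t'))=\max\set{\norm{p-p'}_\infty,d_T(t,t')}.
\]
Let $T_0$ be the countable set of finitely supported elements of $T$. For $t\in T_0$ put
\[
S_t=\set{p\in[0,1)^2: t_j\in\set{0,h_j(p),v_j(p)}\text{ for all }j}.
\]
This is a finite union of dyadic squares, possibly empty. We call $S_t\times\set t$ a \emph{sheet}, and we define $X_\omega$ as the closure of the union of all sheets.
\end{defn}

\begin{lem}\label{l:doubling}
Each $X_\omega$ is $80$-doubling and has Assouad dimension $2$.
\end{lem}
\begin{proof}
If $(p',t')\in X_\omega$ and $t'_j\ne0$, then $t'_j$ is the colour of a strip of level $j$ whose closure contains $p'$. Indeed, this holds on the sheets and passes to limits.

Consider the ball of radius $R$ about $(p,t)\in X_\omega$, and let $0<\rho<R$. All points $(p',t')$ of this ball have $t'_j=t_j$ whenever $r_j>R$. Cover $p+[-R,R]^2$ by $\lceil 2R/\rho\rceil^2$ closed squares of side $\rho$. If $r_j>\rho$, such a square meets the closures of at most two horizontal and two vertical strips of level $j$. So above this square $t'_j$ takes at most five values. Two points above the same square are at distance at most $\rho$ if their $j$-th entries agree whenever $r_j>\rho$. Hence the ball is covered by
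\[
\lceil 2R/\rho\rceil^2\,5^J,\qquad J=\abs{\set{j\ge1:\rho<r_j\le R}},
\]
sets of diameter at most $\rho$. For $\rho=R/2$ we have $J\le1$, which gives the constant $80$. In general $R/\rho\ge2^{J(J-1)/2}$, so $5^J\le C_\varepsilon(R/\rho)^\varepsilon$ for every $\varepsilon>0$. Thus the Assouad dimension is at most $2$. It equals $2$ because $X_\omega$ contains $[0,1]^2\times\set0$.
\end{proof}

\begin{lem}\label{l:embed}
For every infinite-dimensional Banach space $E$ there is a map $\Phi$ from $[0,1]^2\times T$ into $B_E(0,3)$ such that $\frac19d(z,z')\le\norm{\Phi(z)-\Phi(z')}\le5d(z,z')$ for all $z,z'$. The sets $\Phi(X_\omega)$ are $80^7$-doubling.
\end{lem}
\begin{proof}
Choose unit vectors $z_1,z_2,\ldots$ in $E$, each at distance $1$ from the span of the preceding ones. Put $e_0=0$ and $e_c=z_{c+2}$ for $c\ge1$, and define
\[
\Phi((x,y),t)=xz_1+yz_2+\sum_{j\ge1}r_je_{t_j}.
\]
Take two points $((x,y),t)$ and $((x',y'),t')$, and write the difference of their images as $\Delta=P+P'$, where $P=(x-x')z_1+(y-y')z_2$. Then $\norm{P'}\le\frac{16}7d_T(t,t')$, and the upper estimate follows.

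For $c\ne c'$, the vector $e_c-e_{c'}$ is at distance at least $1$ from the span of $z_1,z_2$. So if $d_T(t,t')=r_j$, then $\norm\Delta\ge r_j-2\sum_{i>j}r_i\ge\frac57r_j$. In all cases we obtain $d_T(t,t')\le\frac75\norm\Delta$, and therefore $\norm P\le\frac{21}5\norm\Delta$. Since $\max\set{\abs{x-x'},\abs{y-y'}}\le2\norm P$, the lower estimate follows. The last assertion follows from Lemma~\ref{l:doubling} because $2\cdot45\le2^7$.
\end{proof}

\subsection{Displacements between sheets}

\begin{lem}\label{l:convex}
Let $Y$ be uniformly convex and let $D,\varepsilon>0$. There is $\eta=\eta(\varepsilon)>0$, depending also on $Y$ and $D$, with the following property. If a vector $u$ and a random vector $\xi$ take their values in $B_Y(0,D)$ and satisfy
\[
\norm{\E\xi-u}\le\eta\qquad\text{and}\qquad\E(\norm\xi-\norm u)^+\le\eta,
\]
then $\E\norm{\xi-u}\le\varepsilon$.
\end{lem}
\begin{proof}
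By uniform convexity there is $\tau>0$ such that, for $u,u'\in B_Y(0,D)$, the inequalities $\norm{u'}\le\norm u+\tau$ and $\norm{u+u'}\ge2\norm u-\tau$ imply $\norm{u-u'}\le\varepsilon/2$. Let $u^*$ be a functional of norm one with $u^*(u)=\norm u$. Put $Z_1=(\norm\xi-\norm u)^+$ and $Z_2=(\norm u-u^*(\xi))^+$. Then
\[
\E Z_2=\norm u-u^*(\E\xi)+\E(u^*(\xi)-\norm u)^+\le2\eta .
\]
Hence $Z_1+Z_2\le\tau$ outside an event of probability at most $3\eta/\tau$, and there $\norm{\xi-u}\le\varepsilon/2$. So $\E\norm{\xi-u}\le\varepsilon/2+6D\eta/\tau$, and $\eta=\varepsilon\tau/(12D)$ works.
\end{proof}

In Lemmas~\ref{l:offsets} and~\ref{l:reading} we work in the following setting. The space $Y$ is uniformly convex, $\omega\in\Omega$ is arbitrary, $G$ is a non-empty open subset of $X_\omega$, $D\ge1$, and $f:G\to B_Y(0,D)$ satisfies
\begin{equation}\label{e:bilip}
D^{-1}d(z,z')\le\norm{f(z)-f(z')}\le D\,d(z,z')\qquad(z,z'\in G).
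\end{equation}
For $t\in T_0$ we write $f_t(p)=f(p,t)$. Suppose that a level $j$ is given and that $t_i=0$ for all $i\ge j$. For a colour $c\in\set{1,\ldots,m_j}$, let $t^c$ be obtained from $t$ by changing the $j$-th entry to $c$. Then $S_{t^c}$ is the part of $S_t$ covered by the strips of level $j$ and colour $c$. We define the \emph{displacement}
\[
g_c=f_{t^c}-f_t .
\]
By \eqref{e:bilip}, wherever the functions involved are defined,
\begin{equation}\label{e:offsets}
\norm{g_c(p)}\le Dr_j,\qquad\norm{g_c(p)-g_{c'}(p)}\ge r_j/D\quad(c\ne c').
\end{equation}

\begin{lem}\label{l:offsets}
Let $m$ be a power of two and let $\gamma>0$. There are a power of two $W$, an element $t\in T_0$ and a dyadic square $Q\subset S_t$ such that the following holds for all sufficiently large $j$ with $(m_j,W_j)=(m,W)$. Each $g_c$ is defined on the closure of $Q\cap S_{t^c}$, and
\begin{equation}\label{e:mean}
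\frac1{\abs Q}\int_Q\Big(W\norm{\partial_1g_{h_j(p)}(p)}+\norm{\partial_2g_{v_j(p)}(p)}\Big)\,dp\le\gamma .
\end{equation}
\end{lem}
\begin{proof}
For $t\in T_0$, let $O_t$ be the open set of interior points $p$ of $S_t$ with $(p,t)\in G$. At least one $O_t$ is non-empty. The partial derivatives $\partial_1f_t$ and $\partial_2f_t$ exist almost everywhere in $O_t$ and have norm at most $D$. Put
\begin{align*}
\alpha&=\sup_{t\in T_0}\ \esssup_{p\in O_t}\norm{\partial_1f_t(p)},\\
\beta(\kappa)&=\sup_{t\in T_0}\ \esssup\set{\norm{\partial_2f_t(p)}:p\in O_t,\ \norm{\partial_1f_t(p)}>\alpha-\kappa}\qquad(\kappa>0),
\end{align*}
where null sets are ignored. Let $\beta=\inf_{\kappa>0}\beta(\kappa)$.

We now choose the parameters, and their order matters. With $\eta(\cdot)$ from Lemma~\ref{l:convex}, put $\eta_2=\eta(\gamma/4)$. Choose $\kappa>0$, and then a power of two $W$, so that
\begin{equation}\label{e:choice1}
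\beta(\kappa)-\beta\le\frac{\eta_2}4,\qquad\frac{2D^2}{W\kappa}\le\frac{\eta_2}4 .
\end{equation}
Put $\eta_1=\eta(\gamma/(4W))$ and choose $\delta>0$ so that
\begin{equation}\label{e:choice2}
\delta\le\frac\gamma{4W},\qquad3\delta\le\min\set{\eta_1,\eta_2},\qquad\delta+\frac{2D\delta}\kappa\le\frac{\eta_2}2 .
\end{equation}
For some $t\in T_0$, the set of $p\in O_t$ with $\norm{\partial_1f_t(p)}>\alpha-\delta$ and $\norm{\partial_2f_t(p)}>\beta-\delta$ has positive measure. Pick in it a Lebesgue point of both derivatives, and call their values there $u_1$ and $u_2$. A small dyadic square $Q$ containing this point satisfies $\overline Q\subset O_t$ and
\begin{equation}\label{e:lebesgue}
\E\norm{\partial_1f_t-u_1}\le\delta,\qquad\E\norm{\partial_2f_t-u_2}\le\delta,
\end{equation}
where $\E$ denotes the average over $Q$. Let $\ell$ be the side of $Q$.

Let $(m_j,W_j)=(m,W)$ and write $r=r_j$. We take $j$ so large that $t_i=0$ for $i\ge j$, that $2mWr\le\ell$ and $Dr\le\delta\ell$, and that $G$ contains all points of $X_\omega$ within distance $r$ of the compact set $\overline Q\times\set t$. Then $g_c$ is defined on the closure of $Q\cap S_{t^c}$. For almost every $p\in Q$, put
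\[
\xi(p)=\partial_1f_{t^{h_j(p)}}(p),\qquad\xi'(p)=\partial_1f_{t^{v_j(p)}}(p),\qquad\zeta(p)=\partial_2f_{t^{v_j(p)}}(p).
\]
The function $h_j$ is constant on horizontal segments crossing $Q$. The function $v_j$ is constant on vertical segments crossing $Q$, and on horizontal segments of length $Wr$ crossing one vertical strip. Integrating the derivatives of the displacements along these three kinds of segments and using \eqref{e:offsets}, we get
\[
\norm{\E(\xi-\partial_1f_t)}\le\frac{2Dr}\ell,\qquad\norm{\E(\zeta-\partial_2f_t)}\le\frac{2Dr}\ell,\qquad\norm{\E(\xi'-\partial_1f_t)}\le\frac{2D}W .
\]
Together with \eqref{e:lebesgue} this gives
\begin{equation}\label{e:averages}
\norm{\E\xi-u_1}\le3\delta,\qquad\norm{\E\zeta-u_2}\le3\delta,\qquad\norm{\E\xi'-u_1}\le\delta+\frac{2D}W .
\end{equation}

Almost everywhere $\norm\xi\le\alpha\le\norm{u_1}+\delta$. So Lemma~\ref{l:convex} yields $\E\norm{\xi-u_1}\le\gamma/(4W)$.

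Likewise $\norm{\xi'}\le\alpha$ almost everywhere, while $\E\norm{\xi'}\ge\alpha-2\delta-2D/W$ by \eqref{e:averages}. By Markov's inequality, the set where $\norm{\xi'}\le\alpha-\kappa$ has relative measure at most $(2\delta+2D/W)/\kappa$ in $Q$. Now $\xi'(p)$ and $\zeta(p)$ are the two partial derivatives of $f$ on one and the same sheet. So $\norm\zeta\le\beta(\kappa)$ almost everywhere outside that set. By \eqref{e:choice1} and \eqref{e:choice2},
\[
\E(\norm\zeta-\norm{u_2})^+\le\beta(\kappa)-\beta+\delta+\frac D\kappa\Big(2\delta+\frac{2D}W\Big)\le\eta_2 .
\]
A second application of Lemma~\ref{l:convex} yields $\E\norm{\zeta-u_2}\le\gamma/4$. Using \eqref{e:lebesgue} once more, we see that the left side of \eqref{e:mean} is
\[
W\,\E\norm{\xi-\partial_1f_t}+\E\norm{\zeta-\partial_2f_t}\le W\Big(\frac\gamma{4W}+\delta\Big)+\frac\gamma4+\delta\le\gamma. \qedhere
\]
\end{proof}

\subsection{Reading the colours in the target}

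\begin{defn}\label{d:readable}
Let $U$ be a subset of a Banach space, let $D\ge1$ and $0<r\le1$, and let $L$ be a multiple of $4m$. Split $\set{1,\ldots,L}$ into consecutive \emph{blocks} of length $2m$. A word $(c_1,\ldots,c_L)\in\set{1,\ldots,m}^L$ is \emph{$(D,r)$-readable in $U$} if there are points $a_i,b_i\in U$, $1\le i\le L$, such that
\begin{itemize}
\item[(i)] $\norm{a_1}\le D$, $\norm{a_{i+1}-a_i}\le2Dr$ for $i<L$, and $\norm{b_i-a_i}\le Dr$ for $i\le L$;
\item[(ii)] for at least half of the blocks, all $i,i'$ in the block satisfy
\[
\norm{(b_i-a_i)-(b_{i'}-a_{i'})}\ \begin{cases}\le r/(4D)&\text{if }c_i=c_{i'},\\ \ge3r/(4D)&\text{if }c_i\ne c_{i'}.\end{cases}
\]
\end{itemize}
\end{defn}

For a dyadic interval $I\subset[0,1)$ with $\abs I\ge4m_jr_j$, let $\omega_j[I]$ be the word formed by the colours of the horizontal strips of level $j$ in $[0,1)\times I$, from bottom to top. It is uniformly distributed among the words of length $\abs I/r_j$.

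\begin{lem}\label{l:reading}
Let $f$ be as in \eqref{e:bilip}, with values in $U\cap B_Y(0,D)$, and let $m$ be a power of two. There is a dyadic interval $I$ such that $\omega_j[I]$ is $(D,r_j)$-readable in $U$ for infinitely many $j$ with $m_j=m$.
\end{lem}
\begin{proof}
Apply Lemma~\ref{l:offsets} with $\gamma=1/(48Dm^2)$ to obtain $W$, $t$ and $Q=I'\times I$. There are infinitely many $j$ with $(m_j,W_j)=(m,W)$. Take one for which \eqref{e:mean} holds and $2mWr_j\le\abs I$. We write $r=r_j$ and $\omega_j[I]=(c_1,\ldots,c_L)$.

Tile $Q$ by rectangles of width $mWr$ and height $2mr$. Each tile meets $2m$ horizontal strips, which form a block, and exactly one vertical strip of each colour. Call a tile \emph{good} if the average over it of the integrand in \eqref{e:mean} is at most $2\gamma$. At least half of the tiles are good. So there is a column of tiles in which at least half are good. Let $x_0$ be the abscissa of its left side.

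Consider a good tile in this column. The average of $\norm{\partial_1g_{c_i}}$ over its intersection with the $i$-th horizontal strip is at most $4m\gamma/W$. By Fubini's theorem, this intersection contains a horizontal segment crossing the tile, at some height $y_i$, on which $g_{c_i}$ oscillates by at most
\[
\frac{4m\gamma}W\cdot mWr=\frac r{12D}.
\]
In the same way, the vertical strip of colour $c$ contains a vertical segment crossing the tile, at some abscissa $x_c$, on which $g_c$ oscillates by at most $2m\gamma\cdot2mr=r/(12D)$. For the indices $i$ which belong to the other tiles of the column, let $y_i$ be any height in the $i$-th strip. Put
\[
a_i=f_t(x_0,y_i),\qquad b_i=f_{t^{c_i}}(x_0,y_i).
\]
Condition (i) of Definition~\ref{d:readable} follows from \eqref{e:bilip}.

Let $i,i'$ belong to the block of a good tile, and put $c=c_i$. Note that $b_i-a_i=g_c(x_0,y_i)$. Moving horizontally from $(x_0,y_i)$ to $(x_c,y_i)$ and then vertically to $p=(x_c,y_{i'})$, we get
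\[
\norm{(b_i-a_i)-g_c(p)}\le\frac{2r}{12D}.
\]
Moving horizontally from $(x_0,y_{i'})$ to $p$, we get
\[
\norm{(b_{i'}-a_{i'})-g_{c_{i'}}(p)}\le\frac r{12D}.
\]
If $c_{i'}=c$, then $g_c(p)=g_{c_{i'}}(p)$. Otherwise these two vectors are at least $r/D$ apart by \eqref{e:offsets}. This proves (ii).
\end{proof}

The next lemma is the only place where the target has to be doubling.

\begin{lem}\label{l:counting}
Let $U$ be a doubling subset of a Banach space and let $D\ge1$. There are $m_0,C',q>0$ such that, for all $m\ge m_0$, all $0<r\le1$ and all multiples $L$ of $4m$, the proportion of words in $\set{1,\ldots,m}^L$ which are $(D,r)$-readable in $U$ is at most $C'r^{-q}2^{-L}$.
\end{lem}
\begin{proof}
Let $C,q$ be as in \eqref{e:packing}, and let $A$ be a maximal $s$-separated subset of $U$, where $s=r/(20D)$. A ball of radius $3Dr$ contains at most $N=C(60D^2)^q$ points of $A$. The ball of radius $2D$ about the origin contains at most $C'r^{-q}$ of them, where $C'=C(40D^2)^q$. Neither $N$ nor $C'$ depends on $m$, $r$ or $L$.

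Given a readable word, choose $a_i,b_i$ as in Definition~\ref{d:readable}, and points $\bar a_i,\bar b_i\in A$ within distance $s$ of them. By (i), $\norm{\bar a_1}\le2D$, and both $\bar a_{i+1}$ and $\bar b_i$ lie within $3Dr$ of $\bar a_i$. So there are at most $C'r^{-q}N^{2L}$ possible sequences $(\bar a_i,\bar b_i)_{i\le L}$. We also mark exactly half of the blocks, all of them satisfying (ii). There are at most $2^L$ possible markings.

Since $4s<r/(4D)$, for $i,i'$ in a marked block we have
\[
c_i=c_{i'}\iff\norm{(\bar b_i-\bar a_i)-(\bar b_{i'}-\bar a_{i'})}<\frac r{2D}.
\]
So the sequence $(\bar a_i,\bar b_i)$ determines the partition of each marked block into classes of equal letters. There are at most $m$ classes, which leaves at most $m^m$ possibilities for the letters of the block. There are $L/(4m)$ marked blocks, and $L/2$ letters lie outside them. Hence the number of readable words is at most
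\[
C'r^{-q}N^{2L}\cdot2^L\cdot m^{L/4}\cdot m^{L/2}=C'r^{-q}\big(2N^2m^{-1/4}\big)^Lm^L .
\]
It suffices to take $m_0=(4N^2)^4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Part (a) is contained in Lemmas~\ref{l:doubling} and~\ref{l:embed}. For (b), we may renorm the ambient space $Y$ of $U$ and assume that it is uniformly convex. For each integer $D\ge1$, fix a power of two $m(D)\ge m_0$, where $m_0$ is given by Lemma~\ref{l:counting}. Let $I$ be a dyadic interval. For $j$ with $m_j=m(D)$ and $4m_jr_j\le\abs I$, consider the event that $\omega_j[I]$ is $(D,r_j)$-readable in $U$. It depends on finitely many entries of $\omega$, and its probability is at most
\[
C'r_j^{-q}\,2^{-\abs I/r_j}.
\]
These bounds are summable in $j$, and there are only countably many pairs $(D,I)$. By the Borel--Cantelli lemma, almost every $\omega$ has the property that, for every $(D,I)$, only finitely many of these events occur.

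Fix such an $\omega$, and suppose that $f$ embeds a non-empty open subset of $X_\omega$ into $U$. For some integer $D$, the map $f$ satisfies \eqref{e:bilip} and takes its values in $B_Y(0,D)$. Lemma~\ref{l:reading}, applied with $m=m(D)$, provides an interval $I$ for which infinitely many of the events occur. This contradiction proves (b). The last assertion follows by taking the sets $\Phi(X_\omega)\subset\ell_2$ of Lemma~\ref{l:embed}.
\end{proof}

\section{Concluding remarks}\label{s:concluding}

\begin{rem}
In part (b) of Theorem~\ref{t:main}, the doubling condition on $U$ cannot be weakened to finiteness of the upper box dimension. Indeed, for $r_{j+1}\le\rho<r_j$ the space $T$ is covered by $\prod_{i\le j}(m_i+1)\le1/r_j\le1/\rho$ balls of radius $\rho$. So $\Phi([0,1]^2\times T)$ is a compact subset of $\ell_2$ of upper box dimension at most $3$, and it contains copies of all the $X_\omega$. We do not know whether one subset of $\ell_2$ of finite upper box dimension can contain copies of all compact $K$-doubling subsets of $\ell_2$ when $K$ is large.
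\end{rem}

Since the exceptional set in Theorem~\ref{t:main} is null, nothing is gained by allowing countably many targets, or by cutting the space into countably many pieces.

\begin{cor}\label{c:countable}
For each $n\ge1$, let $U_n$ be a doubling subset of a superreflexive space $Y_n$. Then every infinite-dimensional Banach space contains a compact $80^7$-doubling set which is not a countable union of sets each of which embeds into some $U_n$.
\end{cor}
\begin{proof}
The closures $\overline{U_n}$ are doubling. So there is an $\omega$ such that no non-empty open subset of $X_\omega$ embeds into any $\overline{U_n}$. Suppose that $X_\omega=\bigcup_iA_i$, where each $A_i$ embeds into some $U_n$. By Baire's theorem, some $\overline{A_i}$ has non-empty interior in $X_\omega$. An embedding of $A_i$ into $U_n$ extends to an embedding of $\overline{A_i}$ into $\overline{U_n}$, a contradiction. Hence the set $\Phi(X_\omega)$ of Lemma~\ref{l:embed} is as required.
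\end{proof}

For $U_n=Y_n=\R^n$, this recovers the negative solution of the Lang--Plaut problem in the form given in~\cite{OpenAI}. One may add to the list of targets any countable family of counterexamples to that problem.

\begin{cor}\label{c:dimension}
A superreflexive Banach space $E$ is finite-dimensional if and only if, for every $K$, it has a doubling subset into which all its compact $K$-doubling subsets embed.
\end{cor}
\begin{proof}
If $E$ is finite-dimensional, take $E$ itself. Otherwise apply Corollary~\ref{c:countable} with $Y_n=E$.
\end{proof}

We end with a large scale version. A map $\varphi$ between subsets of normed spaces is a \emph{quasi-isometric embedding} if there is $D\ge1$ such that
\[
D^{-1}\norm{z-z'}-D\le\norm{\varphi(z)-\varphi(z')}\le D\norm{z-z'}+D
\]
for all $z,z'$ in its domain.

\begin{prop}\label{p:large}
There is an absolute constant $K'$ with the following property. For every doubling subset $U$ of a superreflexive space $Y$, there is a $1$-separated $K'$-doubling subset of $\ell_2$ which has no quasi-isometric embedding into $U$.
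\end{prop}
\begin{proof}
Let $K=80^7$. By Lemma~\ref{l:embed} and a translation, each $X_\omega$ has a $K$-doubling bi-Lipschitz copy $X'_\omega$ in $\set{z\in\ell_2:3\le\norm z\le9}$. For $n\ge0$, let $F_n$ be a maximal $1$-separated subset of $8^nX'_\omega$. The set $Z_\omega=\bigcup_nF_n$ is $1$-separated.

Consider a ball of radius $R$ in $Z_\omega$. The union of the sets $F_n$ with $9\cdot8^n\le R/4$ has diameter at most $R/2$. If the ball meets two of the remaining sets, say $F_n$ and $F_{n'}$ with $n<n'$, then $\frac{15}8\cdot8^{n'}\le2R<72\cdot8^n$, so $n'=n+1$. Thus it meets at most two of them. Its intersection with each is covered by $K^3$ sets of diameter at most $R/2$. Hence $Z_\omega$ is $K'$-doubling with $K'=2K^3+1$.

Assume, as we may, that $Y$ is uniformly convex. Fix a free ultrafilter $\mathcal U$ on the non-negative integers. The ultrapower $Y_{\mathcal U}$ is uniformly convex as well. Let $U_\infty\subset Y_{\mathcal U}$ consist of the classes of all bounded sequences $(8^{-n}u_n)$ with $u_n\in U$. The estimate \eqref{e:packing} passes to $U_\infty$, with a larger constant $C$. So $U_\infty$ is doubling, and it does not depend on $\omega$. By Theorem~\ref{t:main}, we can choose $\omega$ such that $X'_\omega$ does not embed into $U_\infty$.

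Suppose that $\varphi:Z_\omega\to U$ is a quasi-isometric embedding. For $x\in X'_\omega$, pick $z_n(x)\in F_n$ within distance $1$ of $8^nx$. The sequence $(8^{-n}\varphi(z_n(x)))$ is bounded. Sending $x$ to its class defines an embedding of $X'_\omega$ into $U_\infty$, which is a contradiction.
\end{proof}

\end{document}
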